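\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\fo}{\mathfrak o}
\newcommand{\tA}{\tilde A}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Tr}{Tr}
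\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Newton above irregular Hodge in rank 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Mazur's inequality for exponential sums on varieties of any dimension. Given a character of $p$-power order on the complement of a simple normal crossing divisor, we bound the Newton polygon of each cohomology group from below in terms of Kato's refined Swan conductor. The proof carries out Dwork's estimates inside the de Rham--Witt complex. It needs no lifting, no nondegeneracy and no restriction on $p$. It follows that the irregular Hodge polygon of a function over a number field bounds the Newton polygons of almost all of its reductions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
An exponential sum over a finite field is an algebraic integer. One may ask how large it is, and how divisible it is by the characteristic $p$. The first question is answered by the theory of weights, while the second belongs to Hodge theory. For example, the Frobenius eigenvalues of a smooth proper variety are at least as divisible by $p$ as its Hodge numbers predict: the Newton polygon lies above the Hodge polygon. This was conjectured by N.~Katz and proved by B.~Mazur and A.~Ogus, \cite{maz}, \cite[\S8]{bo}.

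For exponential sums the predicted valuations have to be fractions, as one sees from Stickelberger's theorem on Gauss sums. Their denominators come from wild ramification at infinity. The purpose of this article is to prove the corresponding inequality on varieties of arbitrary dimension.

We recall what was known. Using the method of B.~Dwork \cite{dwo}, A.~Adolphson and S.~Sperber bounded the Newton polygon of a nondegenerate Laurent polynomial on a torus, \cite{as}. C.~Liu and D.~Wei extended their bound to characters of order $p^n$, \cite{lw}. On an arbitrary curve the bound is due to J.~Kramer-Miller for odd $p$, see \cite{km1}, \cite{km2} and also \cite{kmu}.

In characteristic zero, P.~Deligne attached a filtration with fractional indices to a function on a curve, guided by the analogy with exponential sums, \cite{del}. J.-D.~Yu defined this \emph{irregular Hodge filtration} in all dimensions \cite{yu}, and H.~Esnault, C.~Sabbah and Yu proved that its spectral sequence degenerates, \cite{esy}. It has been expected to bound Newton polygons in general; see \cite{km1}, and \cite{fsy} for the case of Kloosterman moments. The difficulty is that Dwork's estimates use a lift of Frobenius of the form $t\mapsto t^p$ along the poles. Beyond curves and toric varieties, such lifts usually exist only locally along the polar divisor.

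Our main result, Theorem A, proves the inequality for every character of $p$-power order on the complement of a simple normal crossing divisor in a smooth proper variety. We place Dwork's local spaces inside the de Rham--Witt complex, whose Frobenius is canonical. There they glue to a lattice, whose graded pieces are Koszul complexes of the refined Swan conductor. The valuations we use are variants of the Gauss norms of C.~Davis, A.~Langer and T.~Zink \cite{dlz}. The final count of lengths follows N.~Nygaard's proof of Mazur's theorem, \cite{nyg}.

As applications, we obtain the expected bound by irregular Hodge numbers (Theorem B) and a divisibility theorem for exponential sums (\S\ref{div}).

\section{Theorems A and B}
Let $k=\F_q$ have characteristic $p$. Let $X/k$ be smooth, proper and connected of dimension $d$, let $D=\sum D_j$ be a simple normal crossing divisor, and put $U=X\smallsetminus D$. Fix $n\ge1$, a primitive $p^n$-th root of unity $\zeta\in\overline\Q_p$, and a character $\chi:\pi_1(U)\to\langle\zeta\rangle$. We write $\chi(x)$ for its value on the Frobenius of a closed point $x$.

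Let $\cL$ be the unit-root overconvergent $F$-isocrystal with these Frobenius eigenvalues, and write $H^m_c(U,\chi)=H^m_{c,\mathrm{rig}}(U,\cL)$. By \cite{el}, the $L$-function of $\chi$ is the alternating product of the characteristic polynomials of Frobenius on these groups.

\subsection{Statement of Theorem A}
Fix a divisor $R=\sum R_jD_j$ such that $R_j$ is at least the Swan conductor of $\chi$ along $D_j$. For $w\in\Q$ put
\[
\gr_w=\begin{cases}0&w<0,\\ \cO_X&w=0,\\
\cO_X(\fl{wR})/\cO_X(\fl{(w-\epsilon)R})&w>0\quad(0<\epsilon\ll1).\end{cases}
\]
There are products $\gr_w\otimes\gr_{w'}\to\gr_{w+w'}$. The refined Swan conductor of $\chi$ is a section $\rho$ of $\Omega^1_X(\log D)\otimes\gr_1$; we recall it in \S\ref{bk}. For the Artin--Schreier character of a function $f$ with poles bounded by $R$, it is the class of $\dd f$.

\begin{defn}
For rational $\lambda\ge0$, let $\cG^\lambda$ be the complex with $\Omega^i_X(\log D)\otimes\gr_{\lambda-d+i}$ in degree $i$ and with differential $\rho\wedge$. Put
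\[
h^\lambda_m=\dim_k H^{2d-m}(X,\cG^\lambda).
\]
The \emph{Hodge slopes} $\lambda_1\le\lambda_2\le\cdots$ in degree $m$ are the numbers $\lambda$, each repeated $h^\lambda_m$ times.
\end{defn}

\begin{thmA}
Let $s_1\le\dots\le s_N$ be the valuations of the Frobenius eigenvalues on $H^m_c(U,\chi)$, normalized so that $q$ has valuation $1$. Then there are at least $N$ Hodge slopes in degree $m$, and
\[
s_1+\dots+s_l\ \ge\ \lambda_1+\dots+\lambda_l\qquad(1\le l\le N).
\]
\end{thmA}

\begin{remark}\label{clean}
Suppose $\rho$ vanishes nowhere on the support of $R$; this is Kato's cleanliness condition, \cite{kat94}. For $\lambda>d$ the complex $\cG^\lambda$ is then the Koszul complex of a nowhere vanishing section, so it is exact. The Hodge slopes are therefore finite in number and lie in $[0,d]$. In general there may be infinitely many. If $D=0$ and $\chi=1$, Serre duality gives $h^\lambda_m=\dim H^{m-\lambda}(X,\Omega^\lambda_X)$, and we recover the theorem of Mazur and Ogus.
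\end{remark}

\subsection{Statement of Theorem B}
Let $Y$ be a smooth quasi-projective variety of dimension $d$ over a number field, and let $f$ be a regular function on $Y$. Spread both out over a ring of $S$-integers. Denote by $F^\bullet$ the irregular Hodge filtration, recalled in \S\ref{B}.

\begin{thmB}
For all but finitely many primes $\mathfrak p$, every nontrivial additive character $\theta$ of the residue field and every $m$, the Newton polygon of $H^m_c(Y_{\mathfrak p},\theta(f))$ lies on or above the polygon in which the slope $\lambda$ has multiplicity
\[
\dim\gr_F^{d-\lambda}H^{2d-m}_{\mathrm{dR}}(Y,\dd+\dd f).
\]
\end{thmB}

We do not treat twists by characters of order prime to $p$, nor representations of higher rank.

\section{Background}
A \emph{chart} is an affine open $X'=\Spec A$ of $X$ with an \'etale map
\[
k[t_1,\dots,t_r,t_{r+1}^{\pm1},\dots,t_d^{\pm1}]\to A
\]
such that, after renumbering, $D\cap X'$ is the union of the divisors $D_j\cap X'=\{t_j=0\}$ for $j\le r$. We write $U'=U\cap X'$. Charts cover $X$, and an affine open subset of a chart is a chart.

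\subsection{The Brylinski--Kato filtration}\label{bk}
Since $U'$ is affine, Artin--Schreier--Witt theory gives $a=(a_0,\dots,a_{n-1})\in W_n(\cO(U'))$, unique modulo $F-1$, with
\[
\chi(x)=\zeta^{\Tr a(x)},\qquad \Tr:W_n(k(x))\to\Z/p^n .
\]
For an index $0\le\nu<n$ we always write $h=n-1-\nu$.

For an effective divisor $S$ supported on $D$, let $\fil_SW_n$ be the group of Witt vectors with $a_\nu\in\cO(\fl{S/p^h})$ for all $\nu$. The same formula defines $\fil_NW_n(K_j)$, where $K_j$ is the henselian field at $D_j$. The \emph{level} of a vector is the least $N\ge0$ for which it lies in $\fil_N$. The Swan conductor along $D_j$ is the least level of a vector representing $\chi$ over $K_j$, \cite{bry}, \cite{kat89}. If $y$ has level $N$, then $(F-1)y$ has level $pN$.

The next lemma is known, cf.\ \cite{kat94}, \cite{ks}. We include the proof.

\begin{lem}\label{rep}
On a chart, $\chi$ is represented by some $a\in\fil_RW_n$.
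\end{lem}
\begin{proof}
Take a representative $a\in\fil_SW_n$ with $S\ge R$, and suppose $N=S_j>R_j$. There is $y\in W_n(K_j)$ with $a-(F-1)y\in\fil_{N-1}$. Then $y$ has level at most $N/p$, so $a\equiv Fy$ modulo $\fil_{N-1}$.

Two vectors of $\fil_N$ are congruent modulo $\fil_{N-1}$ exactly when their $\nu$-th components agree up to poles of order less than $N/p^h$. This is seen by multiplying with $[t_j^{N/p^{n-1}}]$. Hence the part of $a_\nu$ with a pole of order exactly $N/p^h$ along $D_j$ is zero or a $p$-th power. Since $D_j$ is normal, its $p$-th root is the restriction of some $y'_\nu\in\Gamma(X',\cO(\fl{S/p^{h+1}}))$. Then $a-(F-1)y'\in\fil_{S-D_j}W_n$, and we conclude by induction.
\end{proof}

For such an $a$, we let $\rho$ be the class of
\[
F^{n-1}\dd a=\sum_\nu a_\nu^{p^h-1}\dd a_\nu\in\Omega^1_X(\log D)(R).
\]
Two choices of $a$ differ by $(F-1)y$ with $y\in\fil_{\fl{R/p}}$, and $F^{n-1}\dd F=0$. So these classes glue to a section of $\Omega_X^1(\log D)\otimes\gr_1$. Up to sign it is the refined Swan conductor of \cite{kat89}. Multiplying $\rho$ by an element of $k^\times$ does not change the numbers $h^\lambda_m$.

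\subsection{The de Rham--Witt complex of a chart}
Let $\tA$ be the $p$-adically complete lift of $A$ that is formally \'etale over $W(k)[t_1,\dots,t_d]$, and let $B$ be the completion of $\tA[1/t_1\cdots t_r]$. Let $\sigma$ be the lift of Frobenius with $\sigma(t_j)=t_j^p$. Write $\Lambda^\bullet$ for the exterior algebra over $\Z_p$ on the symbols $\dlog t_j$. For $\mu\in\Z[1/p]^d$ put
\[
\Lambda^i_\mu=\{\eta\in\Lambda^i:\ (\textstyle\sum\mu_j\dlog t_j)\wedge\eta\in\Lambda^{i+1}\}.
\]
The description of the de Rham--Witt complex by integral forms (\cite[I.2]{ill}, \cite[\S4]{blm}) reads
\begin{equation}\label{drw}
W\Omega^i(U')=\prod_{\mu\in\Z[1/p]^d\cap[0,1)^d}t^\mu B\otimes\Lambda^i_\mu .
\end{equation}
Products and $\dd$ are computed termwise. Moreover $F(t^\mu f\otimes\eta)=t^{p\mu}\sigma(f)\otimes\eta$ and $V=pF^{-1}$. In particular $V^lW\Omega^i$ consists of the elements whose components $\xi_\mu$ all lie in $p^lt^\mu B\otimes\Lambda^i$.

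The factor $\mu=0$ is the de Rham complex of $B$, with $t_j$ mapping to $[t_j]$. The projection $W\Omega^i\to\Omega^i$ is $\xi\mapsto\xi_0\bmod p$. Replacing $B$ by $\tA$ in \eqref{drw} gives the logarithmic de Rham--Witt complex $W\Omega^\bullet_X(\log D)$ on $X'$, see \cite{mat}.

\subsection{Valuations}\label{val}
Let $r_0$ be the least common multiple of the nonzero $R_j$. Let $\fo=\Z_p[\varpi]$ with $\varpi^{r_0}=\zeta-1$. It is totally ramified of degree $e=r_0(p-1)p^{n-1}$, and we let $\sigma$ and $F$ act trivially on it. Normalize $v(p)=1$ and put
\[
c=\frac1{p-1},\qquad b=pc=c+1 .
\]
The \emph{weight} of $\mu\in\Z[1/p]^d$ is
\[
w(\mu)=\inf\{y\ge0:\ \mu_j\ge-yR_j\text{ for }j\le r\}\in[0,\infty].
\]
A \emph{term} of valuation $s/e$ and weight $w(\mu)$ is an element of $\varpi^st^\mu\tA\otimes\fo\otimes\Lambda^\bullet$, where $s\in\Z$.

\begin{defn}
Let $\beta>0$ and $\xi\in W\Omega^\bullet(U')\otimes\fo[1/p]$. We define $v_\beta(\xi)$ by declaring that $v_\beta(\xi)\ge u$ if each component $\xi_\mu$ is a $p$-adically convergent sum of terms with
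\[
\text{valuation}-\beta\cdot\text{weight}\ \ge\ u .
\]
\end{defn}

Since $t^\mu\tA$ is $p$-saturated in $t^\mu B$, this can be said as follows. For each $s$, the coefficients of $\xi$ modulo $\varpi^{s+1}$ vanish if $s/e<u$, and have weight at most $(s/e-u)/\beta$ otherwise. So the condition is local on $X'$ and is closed under componentwise $p$-adic limits. An element satisfying two such conditions is a sum of terms satisfying both. We have
\[
v_\beta(\xi\xi')\ge v_\beta(\xi)+v_\beta(\xi'),\qquad v_\beta(F\xi)=v_{p\beta}(\xi),\qquad v_c\ge v_b .
\]

\begin{lem}\label{indep}
The function $v_\beta$ does not depend on the coordinates $t_j$.
\end{lem}
\begin{proof}
We have $v_\beta(\sum_{s=0}^{e-1}\varpi^s\xi^{(s)})=\min_s(s/e+v_\beta(\xi^{(s)}))$, so we may take $\xi\in W\Omega^i(U')$. Let $\tau$ be a local equation of $R$. For $0\le y\in\Z[1/p]$ put
\[
P_y=\{\xi:\ [\tau^{p^Ny}]F^N\xi\in W\Omega^i_X(\log D)\text{ for }N\gg0\}.
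\]
This group is independent of coordinates. By \eqref{drw} it consists of the elements of weight at most $y$. Using a basis of $\Lambda^i$ adapted to $\Lambda^i_\mu$, we see that the coefficients of $\xi$ have weight at most $y$ modulo $p^l$ if and only if $\xi\in P_y+V^lW\Omega^i$. They vanish modulo $p^l$ if and only if $\xi\in V^lW\Omega^i$. These conditions determine $v_\beta$.
\end{proof}

\section{Examples of Hodge slopes}
\begin{exa}[Curves]
Let $X$ be a geometrically connected curve of genus $g$. Let $R$ be the Swan divisor, and suppose its support is $D\neq\emptyset$. Then $\rho$ vanishes nowhere, and $\cG^1$ is quasi-isomorphic to $\cO_X(-D)$. In degree $1$, the slopes $0$ and $1$ therefore occur $g-1+\deg D$ times each. A geometric point of conductor $s$ contributes the slopes $1/s,\dots,(s-1)/s$. This is the polygon of \cite{km1}, \cite{km2}.
\end{exa}

\begin{exa}[A smooth polar divisor]
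Let $D$ be smooth and $R=sD$ with $p\nmid s$. Let $\chi$ come from $f\in\Gamma(X,\cO(R))$, and suppose that $f|_D$ has a smooth divisor of zeros. For ample $D$, the archimedean size of these sums is studied in \cite{katz80}. Locally $f=u/t^s$ and $\rho=t^{-s}(\dd u-su\dlog t)$, which vanishes nowhere. The Hodge numbers below $1$ in degree $d$ are
\[
h^0_d=\dim H^0(X,\omega_X(D)),\qquad h^{j/s}_d=\dim H^0(D,\omega_D(jD))\quad(0<j<s).
\]
Thus the fractional slopes are governed by the adjoint linear systems of $D$.
\end{exa}

\section{Theorem A}
Let $L$ be the rank one \'etale sheaf of $\fo$-modules underlying $\cL$, and let $\iota:U\to X$ be the inclusion. Consider the complex of Zariski sheaves
\[
\cW^\bullet=\iota_*(L\otimes_{\Z_p}W\Omega^\bullet_U)[1/p],
\]
with differential $\nabla$. Its Frobenius $\varphi$ is $p^iF$ in degree $i$, and is bijective since $FV=VF=p$. Put
\[
\psi=p^d\varphi^{-1}.
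\]
We construct a $\psi$-stable lattice in $\cW^\bullet$ on one chart in \S\ref{local}. In \S\ref{global} we glue these lattices and compare them with rigid cohomology.

\subsection{Local setting}\label{local}
Fix a chart. Let $E(T)=\exp(\sum_{l\ge0}T^{p^l}/p^l)$ be the Artin--Hasse series. Let $\pi_h$ be the element of the maximal ideal of $\fo$ with $E(\pi_h)=\zeta^{p^\nu}$. Then $v(\pi_h)=c/p^h$ and $\pi_h^{p^h}/\pi_0\equiv1\bmod\varpi$. The following is Dwork's splitting function for Witt vectors, cf.\ \cite{dwo}, \cite{lw}.

\begin{lem}\label{split}
The module $L\otimes B$ has a basis $\eps$ with $F\eps=\alpha\eps$ and $\nabla\eps=\omega\eps$, where $\alpha\in1+\varpi B\otimes\fo$ and $\omega\in B\otimes\fo\otimes\Lambda^1$ satisfy
\[
v_c(\alpha^{\pm1})\ge0,\qquad v_c(\omega)\ge0,\qquad v_b(\omega)\ge-1 .
\]
Modulo terms for which one of the last two inequalities is strict, $\omega\equiv-\pi_0\tilde\rho$, where $\tilde\rho\in t^{-R}\tA\otimes\Lambda^1$ lifts $\rho$.
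\end{lem}
\begin{proof}
Take $a$ as in Lemma \ref{rep}. If $\tilde a_\nu\in t^{-\fl{R/p^h}}\tA$, regarded as a Witt vector by \eqref{drw}, then $V^\nu\tilde a_\nu$ lies in $\fil_RW_n$. Lifting one component at a time, we find such elements with $a=\sum_\nu V^\nu\tilde a_\nu$ in $W_n$. Put
\[
E(f,T)=\exp\Big(\sum_{l\ge0}\sigma^l(f)\,T^{p^l}/p^l\Big),\qquad \alpha=\prod_\nu E(\tilde a_\nu,\pi_h).
\]
For $f\in\tA$, the Dieudonn\'e--Dwork lemma gives $E(f,T)\in1+T\tA[[T]]$. Also $E(t^{-S}f,T)=E(f,t^{-S}T)$. As $v_c(\pi_ht^{-\fl{R/p^h}})\ge0$, the assertions on $\alpha$ follow.

Unit-root Frobenius modules over $B\otimes\fo$ are equivalent to $\fo$-representations of $\pi_1(U')$, \cite[4.1.1]{katz73}. For the module with matrix $\alpha$, the Frobenius eigenvalue at a closed point $x$ with Teichm\"uller lift $\hat x$ is the norm of $\alpha(\hat x)$. This equals
\[
\prod_\nu E(\pi_h)^{\Tr\tilde a_\nu(\hat x)}=\zeta^{\Tr a(x)}=\chi(x).
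\]
By Chebotarev's theorem the module is $L\otimes B$, which gives $\eps$.

The connection commutes with Frobenius, so $\omega+\dlog\alpha=\sigma(\omega)$. Hence
\[
\omega=-\sum_{l\ge0}\sigma^l(\dlog\alpha)=-\sum_\nu\sum_{l\ge0}p^l\gamma_{h,l}\,F^l\dd\tilde a_\nu,\qquad\gamma_{h,l}=\sum_{j=0}^l\pi_h^{p^j}/p^j .
\]
The form $F^l\dd\tilde a_\nu$ is integral of weight at most $y=p^{l-h}$. If $l\le h$, the last summand of $\gamma_{h,l}$ dominates, and $v(p^l\gamma_{h,l})=cy$. If $l\ge h$, we use $\sum_{j\ge0}\pi_h^{p^j}/p^j=\log E(\pi_h)=0$ to get $v(p^l\gamma_{h,l})=by-1$.

So the summands of $\omega$ with $l<h$ have $v_c\ge0$ and $v_b\ge-y>-1$. Those with $l>h$ have $v_b\ge-1$ and $v_c\ge y-1>0$. For $l=h$ we have $p^h\gamma_{h,h}/\pi_0\equiv1\bmod\varpi$, and $\tilde\rho=\sum_\nu F^h\dd\tilde a_\nu$ reduces to $F^{n-1}\dd a$.
\end{proof}

The sheaf $L/\varpi$ is constant, and we fix a generator of it. Since $\eps\bmod\varpi$ is fixed by Frobenius, we may scale $\eps$ by $\Z_p^\times$ so that it reduces to this generator.

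For $x=\xi\eps\in\cW^i(X')$ put $v_\beta(x)=v_\beta(\xi)$ and $x_0=\xi_0\eps$. Lemma \ref{split} gives $v_c(Fx)=v_b(x)$, so
\begin{equation}\label{psi}
v_b(\psi x)=v_c(x)+d-i .
\end{equation}

\begin{defn}
For $\lambda\in\frac1e\Z$ define subcomplexes $N^\lambda\subset K$ of $\cW^\bullet|_{X'}$ by
\begin{align*}
K^i&=\{x\in\cW^i:\ v_b(x)\ge-i,\ v_b(\nabla x)\ge-i-1\},\\
N^\lambda&=\{x\in K:\ v_c(x)\ge\lambda-d,\ v_c(\nabla x)\ge\lambda-d\}.
\end{align*}
Put $G^\lambda=N^\lambda/(N^{\lambda+1/e}+N^\lambda\cap\varpi K)$.
\end{defn}

From \eqref{psi} and the definitions we get
\begin{equation}\label{nyg}
N^0=K,\qquad\psi N^\lambda\subset\varpi^{e\lambda}K,\qquad N^\lambda\cap\varpi^sK=\varpi^sN^{\lambda-s/e}\quad(s\ge0).
\end{equation}
As $\omega$ lies in the factor $\mu=0$, the differential $\nabla$ respects the decomposition \eqref{drw}. The other factors contribute no cohomology.

\begin{lem}\label{hom}
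On the subcomplex $\{x:x_0=0\}$ of $\cW^\bullet|_{X'}$ there is an $\fo$-linear homotopy $H$ with $\nabla H+H\nabla=1$ that raises $v_b$ and $v_c$ by at least $1$. It preserves $K$ and every $N^\lambda$.
\end{lem}
\begin{proof}
Write $\nabla=\sum\dlog t_j\wedge\nabla_j$ with $\nabla_j=\partial_j+\omega_j$ and $\partial_j=t_j\,\partial/\partial t_j$. The $\nabla_j$ commute with each other. Given $\mu\ne0$, choose $j$ with $\mu_j\notin\Z$. On $t^\mu B$ we have $\partial_j(t^\mu f)=t^\mu(\mu_j+\partial_j)f$ and $v(\mu_j)\le-1$. So $\partial_j$ is invertible there, and its inverse raises valuations by at least $1$ without increasing weights.

Therefore
\[
\nabla_j^{-1}=\sum_{l\ge0}(-\partial_j^{-1}\omega_j)^l\,\partial_j^{-1}
\]
converges $p$-adically. By Lemma \ref{split} it raises $v_b$ and $v_c$ by at least $1$. On the factor $\mu$, let $H$ be $\nabla_j^{-1}$ composed with contraction against $\dlog t_j$. Then $\nabla H+H\nabla=1$. The identity $\nabla Hx=x-H\nabla x$ shows that $Hx$ lies in $\cW^\bullet$, and that $H$ preserves $K$ and $N^\lambda$.
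\end{proof}

We now compute $G^\lambda$. Fix a degree $i$, and put $w=\lambda-d+i$ and $u=bw-i$. Consider $x=\xi\eps$ with
\begin{equation}\label{two}
v_b(x)\ge-i,\qquad v_c(x)\ge\lambda-d .
\end{equation}
Since $b-c=1$, a term achieves equality in both exactly when it has weight $w$ and valuation $u$. The terms of $\xi$ of valuation less than $u$ have weight less than $w$. So $\varpi^{-eu}\xi_0$, taken modulo $\varpi$ and terms of weight less than $w$, is an element
\[
\sym(x)\in\Omega^i_X(\log D)\otimes\gr_w .
\]
Here $eu\in\Z$ whenever $\gr_w\ne0$, and otherwise we put $\sym(x)=0$. If either inequality in \eqref{two} is strict, then $\sym(x)=0$.

\begin{lem}\label{symb}
After rescaling in each degree by a constant independent of the chart, $\sym$ induces a quasi-isomorphism $G^\lambda\to\cG^\lambda|_{X'}$.
\end{lem}
\begin{proof}
By Lemma \ref{hom} we may restrict to the factor $\mu=0$. There $\dd$ lowers neither $v_b$ nor $v_c$. By Lemma \ref{split}, the conditions on $\nabla x$ in the definitions of $K$ and $N^\lambda$ then follow from those on $x$.

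For $\mu\in\Z^d$ of finite weight, $bw(\mu)$ and $cw(\mu)$ lie in $\frac1e\Z$. A term for which one inequality of \eqref{two} is strict therefore lies in $\varpi K$ or in $N^{\lambda+1/e}$. So $\sym$ is bijective in each degree on this factor of $G^\lambda$.

Finally $v_b(\dd\xi_0)>-i-1$. The last assertion of Lemma \ref{split} gives
\[
\sym(\nabla x)=\kappa\,\rho\wedge\sym(x),\qquad\kappa=-\pi_0/\varpi^{ec}\bmod\varpi .
\]
Rescale by $\kappa^{-i}$ in degree $i$.
\end{proof}

\subsection{Global setting}\label{global}
The gluing rests on an estimate of the kind used to prove overconvergence of \'etale Frobenius modules, cf.\ \cite{cc}.

\begin{lem}\label{trans}
Let $\eps$ and $\eps'=g\eps$ be the bases of $L\otimes W\cO_{U'}$ coming from two choices made on the same $X'$. Then $v_b(g^{\pm1})\ge0$ and $v_c(g^{\pm1}-1)>0$.
\end{lem}
\begin{proof}
We have $Fg=zg$ with $z=\alpha'/\alpha$. Here $z\equiv1\bmod\varpi$, and $v_c(z)\ge0$ by Lemma \ref{indep}. Fix a component $D_j$. Let $n_u\ge0$ be the pole order of $g$ along $D_j$ modulo terms of valuation greater than $u$. It is finite, because in degree $0$ only finitely many factors of \eqref{drw} contain terms of valuation at most $u$.

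From $Fg=g+(z-1)g$ we get
\[
p\,n_u\le\max\Big(n_u,\ \max_{0<u'\le u}\big(u'R_j/c+n_{u-u'}\big)\Big).
\]
By induction on $u\in\frac1e\Z_{\ge0}$, this gives $n_u\le uR_j/b$. That is, $v_b(g)\ge0$.

By our normalization of the bases, $g-1$ is a sum of terms of valuation at least $1/e$. Each has weight at most its valuation divided by $b$, so $v_c(g-1)\ge(1-1/p)/e$. Exchanging $\eps$ and $\eps'$ gives the statements for $g^{-1}$.
\end{proof}

By Lemmas \ref{indep} and \ref{trans}, the functions $v_b$ and $v_c$ on $\cW^\bullet$ are independent of all choices. So $K$, $N^\lambda$ and $G^\lambda$ are complexes of sheaves on $X$.

\begin{prop}\label{graded}
The maps $\sym$ glue to a quasi-isomorphism $G^\lambda\to\cG^\lambda$. The groups $H^m(X,K)$ are derived $p$-complete.
\end{prop}
\begin{proof}
Let $\sym$ and $\sym'$ be attached to two choices, as in Lemma \ref{trans}. Put $J=\{x\in N^\lambda:v_c(x)>\lambda-d\}$. Both maps vanish on $J$ and on $N^\lambda\cap\varpi K$. Being maps of complexes, they also vanish on $\nabla J$.

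Decompose using the first choice. If $x\in N^\lambda$ and $x_0=0$, then $x=\nabla Hx+H\nabla x$ lies in $\nabla J+J$. By the proof of Lemma \ref{symb}, it remains to consider $x=\varpi^{eu}\eta\eps$ with $\eta\in t^{-\fl{wR}}\tA\otimes\Lambda^i$. Write
\[
x=\varpi^{eu}\eta\eps'+\varpi^{eu}\eta(g^{-1}-1)\eps' .
\]
By Lemma \ref{trans} both summands satisfy \eqref{two}, and the second has $v_c>\lambda-d$. The form $\eta$ has weight at most $w$ in either system of coordinates. So $\sym'(x)$, like $\sym(x)$, is given by the image of $\eta$ under $W\Omega^i\to\Omega^i$. This proves the first assertion.

On a chart, the factor $\mu=0$ of $K$ is complete for the filtration by the $N^\lambda$. Its quotients by the $N^\lambda$ are finite extensions of coherent sheaves, so they are acyclic on affine opens. With Lemma \ref{hom} this gives $K\simeq R\varprojlim K/N^\lambda$. Each $K/N^\lambda$ is killed by a power of $p$, whence the second assertion.
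\end{proof}

Let $v^D_\beta$ be the function of \S\ref{val} formed with $D$ in place of $R$. Let $K^\dagger\subset\cW^\bullet$ consist of the sections $x$ for which, locally, $v^D_\beta(x)$ and $v^D_\beta(\nabla x)$ are both $>-\infty$ for some $\beta>0$. This is independent of $\eps$ by Lemma \ref{trans}. It contains $K[1/p]$ and is stable under $\varphi^{\pm1}$.

For small $\beta$ we have $v^D_\beta(\omega)\ge0$, so the homotopy $H$ preserves $K^\dagger$ as well. On a chart, $K^\dagger$ is thus quasi-isomorphic to its factor $\mu=0$. That factor is $A^\dagger\eps\otimes\Lambda^\bullet$, where
\[
A^\dagger=\varinjlim_N\tA\langle p/(t_1\cdots t_r)^N\rangle\otimes\fo[1/p].
\]
The next comparison follows the pattern of \cite[\S4]{dlz}.

\begin{prop}\label{rigid}
There is a Frobenius-equivariant isomorphism $H^m_{\mathrm{rig}}(U,\cL)\cong H^m(X,K^\dagger)$.
\end{prop}
\begin{proof}
The module $A^\dagger\eps$ carries a connection and a Frobenius structure. By Dwork's trick it is an $F$-isocrystal on $U'$, overconvergent along $X'\smallsetminus U'$. Restriction from such objects to convergent $F$-isocrystals on $U'$ is fully faithful, \cite[Thm.~4.2.1]{ked08}. So $A^\dagger\eps$ is the realization of $\cL$ on $\operatorname{Spf}\tA$.

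Cover $X$ by finitely many charts. For a nonempty set $I$ of them, let $X_I$ be their intersection and $U_I=U\cap X_I$. Embed $X_I$ in the product $\mathfrak P_I$ of the lifts of $X_I$ provided by the charts in $I$. The de Rham cohomology of $\cL$ on the tube of $X_I$ in $\mathfrak P_I$, with overconvergent poles along $D$, is independent of the embedding. The \v Cech complex formed from these computes $R\Gamma_{\mathrm{rig}}(U,\cL)$; see \cite{les}, \cite{ct}.

By \eqref{drw} we have a ring map $\cO(\mathfrak P_I)\to W(\cO(X_I))$ compatible with Frobenius. It sends the ideal of $X_I$ into $VW$, and $(VW)^2\subset pW$. After inverting $p$, it therefore extends to the functions on the closed tube of radius $|p|^{1/2}$, which is affinoid. The local equation $t=t_1\cdots t_r$ of $D$ from one of the charts maps to $[t]$. So a function on the part $|t|^N\ge|p|$ of this tube maps to an element with $v^D_{1/N}>-\infty$. The same holds for differential forms, which are generated by the differentials of the coordinates.

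Over $U_I$ the realization of $\cL$ is $L\otimes\cO$, which maps to $L\otimes W\cO[1/p]$. The overconvergent realization is generated by the pullback of $\eps$ from any chart in $I$. Overconvergent coherent modules are acyclic on the closed tube. Restriction to that tube thus gives a map from the cohomology on $\mathfrak P_I$ to $\Gamma(X_I,K^\dagger)$, compatible with Frobenius and with enlarging $I$.

The induced map to $R\Gamma(X_I,K^\dagger)$ is a quasi-isomorphism. Indeed, we may check this after replacing $\mathfrak P_I$ by one of its factors. The map then becomes the inclusion of $A^\dagger\eps\otimes\Lambda^\bullet$, whose terms are acyclic on affine opens. Passing to \v Cech complexes finishes the proof.
\end{proof}

\begin{prop}\label{lattice}
The image $\Gamma$ of $H^m(X,K)$ in $H^m_{\mathrm{rig}}(U,\cL)$ is a $\psi$-stable lattice over $W(k)\otimes\fo$.
\end{prop}
\begin{proof}
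The group $H^m_{\mathrm{rig}}(U,\cL)$ is finite-dimensional over $\Q_p$ by \cite{ked06}, and $\psi$ is bijective on it. Choose a polynomial $P$ over $\Z_p$ with $P(0)\ne0$ such that $P(\psi)$ kills it.

\emph{The image spans.} It suffices to prove that $P(\psi)$ is a quasi-isomorphism on $K^\dagger/K[1/p]$, because the map $H^m(X,K^\dagger)\to H^m(X,K^\dagger/K[1/p])$ is then zero. We may work on a chart. The operator $\psi$ preserves the contractible part $\{x_0=0\}$. On the quotient by that part it acts in degree $i$ by $p^{d-i}T$, where
\[
Tf=(F^{-1}(\alpha^{-1}f))_0 .
\]
Put $A_b=\{f\in A^\dagger:v_b(f)>-\infty\}$. We must show that any polynomial in $T$ with nonzero constant term is bijective on $A^\dagger/A_b$.

Write $D=D'+D''$, where $D'$ is the support of $R$. Define $v'_\beta$ like $v_\beta$, ignoring poles along $D''$. Define $v''_\beta$ like $v_\beta^D$, ignoring poles along $D'$. By Lemma \ref{split},
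\[
v'_{p\beta}(Tf)\ge v'_\beta(f)\quad(\beta\le c),\qquad v''_{p\beta}(Tf)\ge v''_\beta(f)\quad(\beta>0).
\]
Let $A'$ be the Banach space with valuation $\min(v'_b,v''_1)$. It contains $A_b$ as a closed subspace, both are $T$-stable, and $T$ is locally nilpotent on $A^\dagger/A'$.

Let $f\in A'$ have valuation $\ge0$. Then $v'_b(T^Nf)\ge0$ and $v''_{p^N}(T^Nf)\ge0$. So the terms of $T^Nf$ with a pole along $D''$ have valuation at least $p^N$. Their sum $f_N$ is congruent to $T^Nf$ modulo $A_b$, and both $v'_c(f_N)$ and $v''_{1/p}(f_N)$ are at least $(p-1)p^{N-1}$. Hence $Tf_N$ has valuation at least $(p-1)p^{N-1}$ in $A'$. Thus $T$ has spectral radius $0$ on $A'/A_b$, and the claim follows.

\emph{The image is bounded.} Put $M=H^m(X,K)$ and fix an integer $\lambda>v(P(0))$. By \eqref{nyg}, the complex $K/N^\lambda$ is a finite extension of complexes $G^{\lambda'}$. So $H^m(X,K/N^\lambda)$ is finite by Proposition \ref{graded}. Since $\psi N^\lambda\subset p^\lambda K$, we get $\psi M\subset M_0+p^\lambda M$ for a finitely generated $\Z_p$-module $M_0$.

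The quotient $M'=M/(M_0+P(\psi)M)$ is derived $p$-complete, and
\[
P(0)M'\subset p^\lambda M'\subset p\,P(0)M' .
\]
So $P(0)M'$ is $p$-divisible and derived $p$-complete, hence zero. Therefore $P(0)\Gamma$ lies in the image of $M_0$.
\end{proof}

\subsection{Proof of Theorem A}
\begin{proof}
Poincar\'e duality \cite{ked06} is a perfect Frobenius-equivariant pairing between $H^m_c(U,\chi^{-1})$ and $H^{2d-m}_{\mathrm{rig}}(U,\cL)$, with values in a line on which Frobenius acts by $q^d$. So the Frobenius eigenvalues on the first group are the eigenvalues of $\psi^{[k:\F_p]}$ on the second. Replacing $\chi$ by $\chi^{-1}$ only changes the sign of $\rho$. It therefore suffices to bound the eigenvalues of $\psi^{[k:\F_p]}$.

Let $\Gamma\subset H^{2d-m}_{\mathrm{rig}}(U,\cL)$ be the lattice of Proposition \ref{lattice}. Let $u_1\le\dots\le u_N$ be the valuations of the elementary divisors of the semilinear map $\psi$ on $\Gamma$. Then $\bigwedge^l\psi$ is divisible by $\varpi^{e(u_1+\dots+u_l)}$, so
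\[
s_1+\dots+s_l\ge u_1+\dots+u_l .
\]

Let $0\le\lambda\in\frac1e\Z$, and write $y^+=\max(y,0)$. The submodule $\{x\in\Gamma:\psi x\in\varpi^{e\lambda}\Gamma\}$ has colength $e\sum_j(\lambda-u_j)^+$. By \eqref{nyg} it contains the image of $H^{2d-m}(X,N^\lambda)$. So this colength is at most the length of $H^{2d-m}(X,K/N^\lambda)$.

Filter $K/N^\lambda$ by powers of $\varpi$. By \eqref{nyg} the quotients are the complexes $K/(\varpi K+N^{\lambda-s/e})$ for $s\ge0$. Each of these is an extension of the $G^{\lambda'}$ with $0\le\lambda'<\lambda-s/e$. Thus $G^{\lambda'}$ occurs $e(\lambda-\lambda')$ times in all. Proposition \ref{graded} now gives
\begin{equation}\label{leg}
\sum_j(\lambda-u_j)^+\le\sum_j(\lambda-\lambda_j)^+ .
\end{equation}
Letting $\lambda\to\infty$ shows that there are at least $N$ Hodge slopes. Taking $\lambda=\lambda_l$, which lies in $\frac1e\Z$, we obtain
\[
u_1+\dots+u_l\ \ge\ l\lambda_l-\sum_j(\lambda_l-u_j)^+\ \ge\ l\lambda_l-\sum_j(\lambda_l-\lambda_j)^+=\lambda_1+\dots+\lambda_l .\qedhere
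\]
\end{proof}

\section{Theorem B}\label{B}
Choose a smooth projective compactification $X$ of $Y$ such that $D=X\smallsetminus Y$ has simple normal crossings and $f$ extends to a morphism $X\to\mathbb P^1$. Let $R$ be the polar divisor of $f$. Following \cite{yu}, let $F^\gamma$ be the complex with differential $\dd+\dd f$ whose term in degree $i$ is $\Omega^i_X(\log D)(\fl{(i-\gamma)R})$ for $i\ge\gamma$, and zero for $i<\gamma$.

By \cite[Thm.~1.2.2]{esy}, the maps $H^m(X,F^\gamma)\to H^m_{\mathrm{dR}}(Y,\dd+\dd f)$ are injective for all $m$ and $\gamma$. Their images form the irregular Hodge filtration.

\subsection{Proof of Theorem B}
\begin{proof}
The operator $\dd$ maps $F^\gamma$ into $F^{\gamma+1}$. Hence $F^{d-\lambda}/F^{>d-\lambda}$ is the complex $\cG^\lambda$ formed with $\rho=\dd f$. By the injectivity just recalled,
\[
H^{2d-m}(X,\cG^\lambda)=\gr_F^{d-\lambda}H^{2d-m}_{\mathrm{dR}}(Y,\dd+\dd f).
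\]
Only finitely many $\cG^\lambda$ with $0\le\lambda\le d$ are nonzero. So for almost all $\mathfrak p$, the data $(X,D,f)$ have good reduction and the cohomology of each of these complexes keeps its dimension. We also exclude the primes dividing a nonzero $R_j$.

Near a point of $R$, the function $f$ is a unit times $t^{-R}$. Thus $\dd f/f$ has nonzero residue modulo $\mathfrak p$, and $\rho$ vanishes nowhere. By Remark \ref{clean}, the complexes $\cG^\lambda$ with $\lambda>d$ are exact in both characteristics.

Finally, write $\theta(y)=\zeta^{\Tr(\kappa y)}$ with $\kappa\neq0$. The character $\theta(f)$ is represented by $\kappa f\in\fil_RW_1$ and has $\rho=\kappa\,\dd f$. Theorem A, applied to each connected component, gives the inequalities \eqref{leg}. These add over the components and yield the result.
\end{proof}

\section{Divisibility of exponential sums}\label{div}
Return to the setting of Theorem A, and put $S(\chi)=\sum_{x\in U(\F_q)}\chi(x)$. Write $v_q$ for the valuation with $v_q(q)=1$. The first slope alone gives a divisibility statement, with no condition on $\rho$.

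\begin{coro}
If $\cG^\lambda$ has no hypercohomology for $0\le\lambda<\tau$, then $v_q(S(\chi))\ge\tau$. For $\tau\le1$, this holds as soon as
\[
H^j\big(X,\omega_X(D+\fl{\lambda R})\big)=0\qquad\text{for all }j\text{ and all }0\le\lambda<\tau .
\]
\end{coro}
\begin{proof}
By Theorem A, every Frobenius eigenvalue on every $H^m_c(U,\chi)$ has valuation at least $\tau$. The first assertion follows from the trace formula. For $\lambda<1$, the complex $\cG^\lambda$ is the single sheaf $\omega_X(D)\otimes\gr_\lambda$ placed in degree $d$. This gives the second.
\end{proof}

\begin{thebibliography}{Kra-Upt 24}
\bibitem[Ado-Spe 89]{as} A. Adolphson, S. Sperber, \textit{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. 130 (1989).
\bibitem[Ber-Ogu 78]{bo} P. Berthelot, A. Ogus, \textit{Notes on crystalline cohomology}, Princeton Univ. Press, 1978.
\bibitem[BLM 21]{blm} B. Bhatt, J. Lurie, A. Mathew, \textit{Revisiting the de Rham--Witt complex}, Ast\'erisque 424 (2021).
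\bibitem[Bry 83]{bry} J.-L. Brylinski, \textit{Th\'eorie du corps de classes de Kato et rev\^etements ab\'eliens de surfaces}, Ann. Inst. Fourier 33 (1983).
\bibitem[Che-Col 98]{cc} F. Cherbonnier, P. Colmez, \textit{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).
\bibitem[Chi-Tsu 03]{ct} B. Chiarellotto, N. Tsuzuki, \textit{Cohomological descent of rigid cohomology for \'etale coverings}, Rend. Sem. Mat. Univ. Padova 109 (2003).
\bibitem[DLZ 11]{dlz} C. Davis, A. Langer, T. Zink, \textit{Overconvergent de Rham--Witt cohomology}, Ann. Sci. \'Ec. Norm. Sup. 44 (2011).
\bibitem[Del 07]{del} P. Deligne, \textit{Th\'eorie de Hodge irr\'eguli\`ere}, in Singularit\'es irr\'eguli\`eres, Documents Math\'ematiques 5, Soc. Math. France, 2007.
\bibitem[Dwo 62]{dwo} B. Dwork, \textit{On the zeta function of a hypersurface}, Publ. Math. IH\'ES 12 (1962).
\bibitem[ESY 17]{esy} H. Esnault, C. Sabbah, J.-D. Yu, \textit{$E_1$-degeneration of the irregular Hodge filtration}, J. reine angew. Math. 729 (2017).
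\bibitem[Ete-LeS 93]{el} J.-Y. \'Etesse, B. Le Stum, \textit{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I}, Math. Ann. 296 (1993).
\bibitem[FSY 22]{fsy} J. Fres\'an, C. Sabbah, J.-D. Yu, \textit{Hodge theory of Kloosterman connections}, Duke Math. J. 171 (2022).
\bibitem[Ill 79]{ill} L. Illusie, \textit{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ec. Norm. Sup. 12 (1979).
\bibitem[Kato 89]{kat89} K. Kato, \textit{Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. 83 (1989).
\bibitem[Kato 94]{kat94} K. Kato, \textit{Class field theory, $\mathcal D$-modules, and ramification on higher dimensional schemes, I}, Amer. J. Math. 116 (1994).
\bibitem[Katz 73]{katz73} N. Katz, \textit{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, Springer, 1973.
\bibitem[Katz 80]{katz80} N. Katz, \textit{Sommes exponentielles}, Ast\'erisque 79 (1980).
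\bibitem[Ked 06]{ked06} K. Kedlaya, \textit{Finiteness of rigid cohomology with coefficients}, Duke Math. J. 134 (2006).
\bibitem[Ked 08]{ked08} K. Kedlaya, \textit{Semistable reduction for overconvergent $F$-isocrystals, II}, Compositio Math. 144 (2008).
\bibitem[Ker-Sai 14]{ks} M. Kerz, S. Saito, \textit{Lefschetz theorem for abelian fundamental group with modulus}, Algebra Number Theory 8 (2014).
\bibitem[Kra 21]{km1} J. Kramer-Miller, \textit{$p$-adic estimates of exponential sums on curves}, Algebra Number Theory 15 (2021).
\bibitem[Kra 22]{km2} J. Kramer-Miller, \textit{$p$-adic estimates of abelian Artin $L$-functions on curves}, Forum Math. Sigma 10 (2022).
\bibitem[Kra-Upt 24]{kmu} J. Kramer-Miller, J. Upton, \textit{Newton polygons of sums on curves I: local-to-global theorems}, Math. Ann. (2024).
\bibitem[LeS 07]{les} B. Le Stum, \textit{Rigid cohomology}, Cambridge Tracts in Math. 172, 2007.
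\bibitem[Liu-Wei 07]{lw} C. Liu, D. Wei, \textit{The $L$-functions of Witt coverings}, Math. Z. 255 (2007).
\bibitem[Mat 17]{mat} H. Matsuue, \textit{On relative and overconvergent de Rham--Witt complexes for log schemes}, Math. Z. 286 (2017).
\bibitem[Maz 73]{maz} B. Mazur, \textit{Frobenius and the Hodge filtration (estimates)}, Ann. of Math. 98 (1973).
\bibitem[Nyg 81]{nyg} N. Nygaard, \textit{Slopes of powers of Frobenius on crystalline cohomology}, Ann. Sci. \'Ec. Norm. Sup. 14 (1981).
\bibitem[Yu 14]{yu} J.-D. Yu, \textit{Irregular Hodge filtration on twisted de Rham cohomology}, Manuscripta Math. 144 (2014).
\end{thebibliography}
\end{document}
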